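\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{athm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
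\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Strictly ergodic models for noncommutative dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative Jewett--Krieger theorem: every ergodic automorphism of a von Neumann algebra with separable predual which preserves a faithful normal state is strongly minimal and uniquely ergodic on some weak-* dense separable C*-subalgebra. The same holds for actions of countable amenable groups which are outer actions on factors or are free on the centre. For automorphisms of the hyperfinite II$_1$ factor, the C*-algebra can be prescribed to be the CAR algebra, the Jiang--Su algebra, or any other unital separable simple nuclear $\Z$-stable C*-algebra with a unique trace. We also show that irreducible hyperfinite II$_1$ subfactors with expectation are weak-* closures of C*-irreducible inclusions with the relative Dixmier property.
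\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theorem of Jewett \cite{jewett70} and Krieger \cite{krieger72} is one of the basic links between ergodic theory and topological dynamics. It states that every ergodic automorphism of a standard probability space is isomorphic to a minimal, uniquely ergodic homeomorphism of a compact metric space. These strong topological conditions therefore impose no measurable restriction beyond ergodicity. Weiss and Rosenthal extended the theorem to free actions of countable amenable groups; see \cite{weiss85}, and \cite{fh18,weiss25} for a complete proof.
\medskip

An action on a unital C*-algebra is \emph{strongly minimal} if the only invariant closed left ideals are the trivial ones. The notion goes back to \cite{ll75,avitzour84,lp84}. Bray and S\'eguin \cite{bs26} have recently argued that it is the correct noncommutative form of minimality, in part because it agrees with ergodicity in finite dimensions, and they name a lack of examples as one reason for its neglect. Both points lead to the same question: does every ergodic action on a noncommutative probability space come from a strongly minimal one?
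\medskip

By an \emph{ergodic system} $(\M,G,\varphi)$ we mean an action of a countable group $G$ on a von Neumann algebra $\M$ with separable predual such that $\M^G=\C$, together with an invariant faithful normal state $\varphi$. A \emph{model} for the system is a separable, invariant, weak-* dense unital C*-subalgebra of $\M$ (cf.\ \cite{young21}). An action on a unital C*-algebra is \emph{strictly ergodic} if it is strongly minimal and has exactly one invariant state. Some systems come with a strictly ergodic model, notably the free shifts \cite{ad09}. Others do not: the tensor shift on the CAR algebra fixes pure product states, so it is neither strongly minimal nor uniquely ergodic. We know of no earlier general existence theorem outside the commutative case. Our first result is the Jewett--Krieger theorem for arbitrary von Neumann algebras.

\begin{athm}\label{thm-z}
Every ergodic system $(\M,\Zb,\varphi)$ has a strictly ergodic model.
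\end{athm}

The algebra $\M$ need not be injective or finite. We deduce Theorem \ref{thm-z} from a result on amenable groups.

\begin{athm}\label{thm-amenable}
Let $(\M,G,\varphi)$ be an ergodic system with $G$ amenable. It has a strictly ergodic model in each of the following cases:
\begin{enumerate}
\item $\M$ is a factor and the action is outer.
\item The action on the centre of $\M$ is essentially free.
\end{enumerate}
\end{athm}

Outerness cannot be omitted. Example \ref{ex-inner} is a faithful ergodic action of a locally finite group on the hyperfinite II$_1$ factor $\R$ with no strongly minimal model at all. We do not treat nonamenable groups, and for groups other than $\Zb$ we leave open the mixed case of a non-free action on a nontrivial centre.
\medskip

In the commutative theory, it is a much more delicate matter to find a model on a space given in advance (see \cite{bcl12}). For $\R$, the corresponding problem has the following solution. Here $\Z$ denotes the Jiang--Su algebra.

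\begin{athm}\label{thm-prescribed}
Let $\A$ be a unital, separable, simple, nuclear, $\Z$-stable C*-algebra with a unique tracial state. Every ergodic automorphism of $\R$ has a strictly ergodic model isomorphic to $\A$.
\end{athm}

Thus the strictly ergodic automorphisms of the CAR algebra, of $\Z$, or of a single irrational rotation algebra already realize every ergodic automorphism of $\R$ up to conjugacy. Theorem \ref{thm-inner} gives a version without nuclearity.
\medskip

Our method also applies to inclusions. Following R\o rdam \cite{rordam23}, a unital inclusion $\B\subseteq\A$ is \emph{C*-irreducible} if all intermediate C*-algebras are simple. By \cite{bs26}, this is strong minimality for the conjugation action of $U(\B)$. The inclusion has the \emph{relative Dixmier property} if the norm closed convex hull of every orbit of this action contains a scalar.

\begin{athm}\label{thm-subfactor}
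Let $\M$ be a von Neumann algebra with separable predual, let $\N\subseteq\M$ be a hyperfinite II$_1$ subfactor which is the range of a faithful normal conditional expectation, and let $\B\subseteq\N$ be a weak-* dense UHF algebra. The following are equivalent:
\begin{enumerate}
\item $\N'\cap\M=\C$.
\item There is a separable weak-* dense C*-subalgebra $\A\subseteq\M$ containing $\B$ such that $\B\subseteq\A$ is C*-irreducible and has the relative Dixmier property.
\end{enumerate}
\end{athm}

The classical proofs, such as that of Hansel and Raoult \cite{hr73}, cut orbits into long finite pieces and overwrite the pieces whose statistics are wrong. This requires central projections, so it is unavailable in a factor. Instead, we locate all the unwanted invariant states on one small positive element which is almost central and almost invariant in norm. We then rotate this element into a wandering corner, which no invariant state sees and on which the given operators compress to their expected values. The rotation is an almost invariant unitary, so it can be repeated without damaging earlier estimates.
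\medskip

Several ingredients are borrowed. The small element comes from the convexity argument used for quasicentral approximate units \cite{arveson77}. Moving it into an excising projection and averaging the result is modelled on property (SI) of Matui and Sato \cite{ms12} and its equivariant form \cite{szabo21}. The iteration is an approximation by conjugation in the spirit of \cite{ak70}.
\medskip

Section \ref{sec-prelim} collects notation and elementary facts. In Section \ref{sec-unitaries}, we construct the almost invariant unitaries. In Section \ref{sec-factors}, we use them to build models for factors and subfactors. Section \ref{sec-centre} treats actions which are free on the centre and completes the proofs of Theorems \ref{thm-z} and \ref{thm-amenable}. We prove Theorem \ref{thm-prescribed} in Section \ref{sec-prescribed} and give two examples in Section \ref{sec-examples}.

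\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}

Groups are countable and discrete, with identity $e$. Unless stated otherwise, C*-algebras are unital and subalgebras contain the unit. As in \cite{bs26}, a \emph{C*-flow} $(\A,G)$ is an action of $G$ on a C*-algebra $\A$, written $(s,x)\mapsto sx$. The word \emph{factor} always refers to a von Neumann algebra with trivial centre.
\medskip

For a state $\varphi$ we put $\norm{x}_\varphi=\varphi(x^*x)^{1/2}$. If $\varphi$ is faithful and normal, this norm induces the strong topology on bounded sets. We write $\A_\infty=\ell^\infty(\A)/c_0(\A)$, equip it with the coordinatewise action, and identify $\A$ with the constant sequences. A unitary or positive contraction $x\in\A_\infty$ is always represented by a sequence $(x_j)$ of elements of the same kind.

\subsection{Uniform elements}

Let $(\A,G)$ be a C*-flow with $G$ amenable. A \emph{coboundary} is a linear combination of elements of the form $sy-y$. We let $\norm{x}_G$ denote the distance from $x$ to the coboundaries. The functionals which annihilate the coboundaries are the invariant ones, and the Jordan decomposition of an invariant self-adjoint functional is invariant. The Hahn--Banach theorem therefore gives
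\begin{equation}\label{eq-duality}
\sup_\psi\abs{\psi(x)}\leq\norm{x}_G\leq2\sup_\psi\abs{\psi(x)},
\end{equation}
where $\psi$ runs over the invariant states. For a nonempty finite set $F\subseteq G$, put $m_F(x)=\abs{F}^{-1}\sum_{s\in F}sx$. Then $x-m_F(x)$ is a coboundary, and $m_F$ tends to zero on coboundaries along a right F\o lner sequence. Hence
\begin{equation}\label{eq-averages}
\norm{x}_G=\inf_F\norm{m_F(x)}.
\end{equation}
In particular, $\norm{x}_G$ can be computed in any invariant C*-subalgebra containing $x$. We call $x$ \emph{uniform} if $\inf_{\lambda\in\C}\norm{x-\lambda}_G=0$. In that case $\norm{x-\psi(x)}_G=0$ for every invariant state $\psi$. The uniform elements form a closed subspace.

\begin{lemma}\label{lem-uniform}
Let $(\A,G)$ be a C*-flow with $G$ amenable, and let $\varphi$ be a faithful invariant state. Then $\varphi$ is the only invariant state if and only if every element of $\A$ is uniform. In this case, $(\A,G)$ is strictly ergodic.
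\end{lemma}

\begin{proof}
The equivalence follows from \eqref{eq-duality}. If $x\neq0$ lies in an invariant left ideal, then so does each $m_F(x^*x)$. By \eqref{eq-averages}, these averages approximate the nonzero scalar $\varphi(x^*x)$, so one of them is invertible.
\end{proof}

\subsection{Ergodic systems}\label{sec-ergodic}

Let $(\M,G,\varphi)$ be an ergodic system and let $x\in\M$. The strongly closed convex hull of the orbit of $x$ has a unique element of least $\norm{\cdot}_\varphi$-norm. This element is fixed, so it equals $\varphi(x)$. Consequently, $\varphi$ is the only invariant normal state, and $x-\varphi(x)$ is a $\norm{\cdot}_\varphi$-limit of coboundaries.
\medskip

We let $E$ denote the $\varphi$-preserving conditional expectation onto the centre of $\M$. It is equivariant. The next two facts are well known (see \cite{stormer67} for the first), and their proofs are short.

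\begin{lemma}\label{lem-type}
Let $(\M,G,\varphi)$ be an ergodic system.
\begin{enumerate}
\item Either $\varphi$ is a trace or $\M$ is of type III.
\item If $G=\Zb$ and $\M$ is an infinite-dimensional factor, then the action is outer.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By ergodicity, $\M$ is of type III or semifinite. In the latter case, the modular group of $\varphi$ is implemented by a strongly continuous unitary group $(u_r)$ in $\M$. The action commutes with the modular group, so $(su_r)u_r^*$ is central for each $s\in G$. Thus $E(u_r)^*u_r$ is fixed, and it equals the scalar $\norm{E(u_r)}_\varphi^2$. For small $r$ this scalar is nonzero, so $u_r$ is central. The modular group is therefore trivial.

(2) Let $\alpha$ generate the action and suppose that $\alpha^n=\Ad u$ with $n\geq1$. Then $\alpha(u)=\lambda u$ for a scalar $\lambda$, and $\lambda^n=1$ because $\alpha^n(u)=u$. Hence $u^n$ is a scalar and $\alpha^d=\mathrm{id}$ for $d=n^2$. Every projection $p$ then satisfies $p\leq\sum_{l<d}\alpha^l(p)=d\varphi(p)$. Thus $\varphi(p)\geq1/d$ whenever $p\neq0$, and $\M$ is finite-dimensional.
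\end{proof}

\section{Almost invariant unitaries}\label{sec-unitaries}

In this section, we show how to make finitely many elements almost uniform by a single conjugation. Throughout, $(\A,G)$ is a C*-flow with $G$ amenable, $\varphi$ is an invariant state, and $\E\subseteq\A$ is an invariant C*-subalgebra such that
\begin{equation}\label{eq-standing}
\text{$\varphi|_\E$ is the only invariant state of $\E$ which is normal in the GNS representation of $\varphi|_\E$.}
\end{equation}
The main case is that of an ergodic system, with $\E=\A=\M$. A proper subalgebra $\E$ is needed only in Section \ref{sec-prescribed}.

\begin{defn}
We say that $\E$ has the \emph{correction property} in $\A$ if, for all finite sets $X\subseteq\E$ and $K\subseteq G$ and all $\eps>0$, there is a unitary $v\in\A$ such that
\[
\norm{v-1}_\varphi<\eps,\qquad\norm{sv-v}<\eps,\qquad\norm{v^*xv-\varphi(x)}_G<\eps
\]
for all $s\in K$ and $x\in X$.
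\end{defn}

A \emph{limit state} on $\A_\infty$ is a state of the form $x\mapsto\lim_\omega\psi_j(x_j)$, where $\omega$ is a free ultrafilter on $\Nb$ and the $\psi_j$ are invariant states on $\A$. Limit states are invariant. A positive element $h\in\A_\infty$ is \emph{null} if $\varphi(h_j)\to0$. Our first lemma provides a null element outside of which every limit state behaves like $\varphi$.

\begin{lemma}\label{lem-cutoff}
Let $\D\subseteq\E$ be a separable C*-subalgebra. There is a $G$-invariant null positive contraction $h\in\E_\infty$ which commutes with $\D$ and satisfies
\[
\psi((1-h)x)=\psi(1-h)\,\varphi(x)
\]
for every $x\in\D$ and every limit state $\psi$.
\end{lemma}

\begin{proof}
Let $p\in\E^{**}$ be the complement of the central support of $\varphi|_\E$. It is central and invariant. If $\psi$ is an invariant state of $\E$, then $\psi((1-p)\,\cdot\,)$ is a multiple of $\varphi|_\E$ by \eqref{eq-standing}. Therefore every invariant functional vanishes on $(1-p)(x-\varphi(x))$, for all $x\in\E$.

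Let $Y$ be the quotient of $\E$ by the closure of its coboundaries, so that $Y^*$ is the space of invariant functionals. Choose a net $(h_i)$ of positive contractions in $\E$ converging weak-* to $p$. For finite sets $X\subseteq\D$ and $K\subseteq G$, the tuple
\[
\Big(\varphi(h_i),\ (sh_i-h_i)_{s\in K},\ ([h_i,x])_{x\in X},\ \big((1-h_i)(x-\varphi(x))\big)_{x\in X}\Big)
\]
converges weakly to zero in $\C\oplus\E^K\oplus\E^X\oplus Y^X$. It depends affinely on $h_i$, so by Mazur's theorem some convex combination of the $h_i$ makes it arbitrarily small in norm. Letting $K$ increase to $G$ and $X$ increase to a dense subset of $\D$, we obtain a sequence representing the required element.
\end{proof}

The next lemma performs the rotation, given a suitable place to which $h$ can be moved.

\begin{lemma}\label{lem-rotation}
Let $\D$ and $h$ be as in Lemma \ref{lem-cutoff}. Suppose that $z\in\A_\infty$ satisfies $z^*z=h$ and $hz=0$, and that
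\begin{equation}\label{eq-rotation}
\psi(z^*xz)=\psi(h)\,\varphi(x),\qquad\psi(xzz^*x^*)=0
\end{equation}
for every $x\in\D$ and every limit state $\psi$. Then
\[
v=(1-z^*z-zz^*)^{1/2}+z-z^*
\]
is a unitary with $\norm{v_j-1}_\varphi\to0$ and $\norm{v_j^*xv_j-\varphi(x)}_G\to0$ for all $x\in\D$. Moreover, $\norm{sv-v}\leq2\norm{sz-z}+2\norm{sz-z}^{1/2}$ for all $s\in G$.
\end{lemma}

\begin{proof}
Since $z^*hz=0$, we have $z^2=0$. The skew-adjoint element $a=z-z^*$ thus satisfies $-a^2=z^*z+zz^*$, which is a sum of two orthogonal positive contractions. Hence $v=(1+a^2)^{1/2}+a$ is unitary. The estimate for $\norm{sv-v}$ follows from the inequality $\norm{b^{1/2}-c^{1/2}}\leq\norm{b-c}^{1/2}$ for positive $b$ and $c$.

Let $\psi$ be a limit state with GNS vector $\xi$. By \eqref{eq-rotation}, $z^*x\xi=0$ for all $x\in\D$. Taking $x=1$ shows that
\[
v\xi=(1-h)^{1/2}\xi+z\xi.
\]
As $h$ commutes with $\D$ and $z^*h=0$, we also have $z^*x(1-h)^{1/2}\xi=z^*x\xi=0$ for all $x\in\D$. Both cross terms in $\langle xv\xi,v\xi\rangle$ therefore vanish, and
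\[
\psi(v^*xv)=\psi((1-h)x)+\psi(z^*xz)=\varphi(x).
\]
This holds for every limit state, so \eqref{eq-duality} gives $\norm{v_j^*xv_j-\varphi(x)}_G\to0$. Finally, if $\psi_j=\varphi$ for all $j$, then $\psi(h)=0$ and $v\xi=\xi$. Since the ultrafilter is arbitrary, $\norm{v_j-1}_\varphi\to0$.
\end{proof}

We will obtain the element $z$ from the following condition.

\begin{defn}
We say that $\E$ has the \emph{wandering property} in $\A$ if, for all finite sets $X\subseteq\E$ and $K\subseteq G\setminus\{e\}$ and all $\eps>0$, there is $\delta>0$ such that every positive contraction $h\in\E$ with $\varphi(h)<\delta$ admits a contraction $y\in\A$ satisfying
\[
\norm{hy}<\eps,\qquad\norm{y^*xy-\varphi(x)h}<\eps,\qquad\norm{y^*x(sy)}<\eps
\]
for all $x\in X$ and $s\in K$.
\end{defn}

This definition makes sense without \eqref{eq-standing}. By a diagonal argument, it implies that for every separable C*-subalgebra $\D\subseteq\E$ and every null positive contraction $h\in\E_\infty$ there is $y\in\A_\infty$ with
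\begin{equation}\label{eq-wandering}
hy=0,\qquad y^*xy=\varphi(x)h,\qquad y^*x(sy)=0\qquad(x\in\D,\ s\neq e).
\end{equation}

\begin{prop}\label{prop-correction}
If $G$ is infinite, then the wandering property implies the correction property.
\end{prop}

\begin{proof}
Let $\D\subseteq\E$ be a separable invariant C*-subalgebra containing the given finite set $X$. Choose $h$ as in Lemma \ref{lem-cutoff} and $y$ as in \eqref{eq-wandering}. For a nonempty finite set $F\subseteq G$, put
\[
z=\abs{F}^{-1/2}\sum_{t\in F}ty.
\]
Since $h$, $\varphi$ and $\D$ are invariant, $(ty)^*x(t'y)$ equals $\varphi(x)h$ if $t=t'$ and is zero otherwise, for all $x\in\D$. Thus
\[
hz=0,\qquad z^*xz=\varphi(x)h,\qquad\norm{sz-z}^2\leq\abs{sF\triangle F}/\abs{F}.
\]

For $x\in\D$ and $s\neq e$, we have $(xy)^*s(xy)=y^*x^*(sx)(sy)=0$. The translates of $xyy^*x^*$ are therefore pairwise orthogonal. As $G$ is infinite, every invariant state vanishes on them. Since $zz^*\leq\sum_{t\in F}t(yy^*)$ and $\D$ is invariant, every invariant state also vanishes on $xzz^*x^*$. Thus Lemma \ref{lem-rotation} applies. If $F$ is a sufficiently invariant F\o lner set, then $v_j$ is the required unitary for all large $j$.
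\end{proof}

It remains to verify the wandering property for outer actions on factors. Ergodicity plays no role here, and the group may be trivial.

\begin{lemma}\label{lem-wandering}
Let $G$ act outerly on a factor $\M$ of type II$_1$ or III, preserving a faithful normal state $\varphi$.
\begin{enumerate}
\item For all finite sets $X\subseteq\M$ and $K\subseteq G\setminus\{e\}$ and all $\eta>0$, there is a nonzero projection $f\in\M$ with $\norm{f(x-\varphi(x))f}<\eta$ and $\norm{fx(sf)}<\eta$ for all $x\in X$ and $s\in K$.
\item $\M$ has the wandering property in itself.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As a C*-algebra, $\M$ is simple and infinite-dimensional, so its pure states are weak-* dense in its state space \cite[11.2.4]{dixmier77}. Limits of pure states can be excised \cite[Proposition 2.3]{aap86}: there are positive elements $a$ of norm one for which $\max_{x\in X}\norm{a(x-\varphi(x))a}$ is arbitrarily small. For a suitable such $a$, the projection $1_{[1/2,1]}(a)$ satisfies the first inequality.

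By \cite[Theorem 1.2.1]{connes75}, if $\theta$ is an outer automorphism of $\M$, then every nonzero projection dominates nonzero projections $f$ with $\norm{f\theta(f)}$ arbitrarily small. Taking $\theta=\Ad u\circ s$ for a unitary $u$, we can make $\norm{fu(sf)}$ small. Every $x\in X$ is a linear combination of four unitaries, and all these inequalities pass to subprojections. Finitely many applications therefore give $f$.

(2) We may assume that $X$ consists of contractions. Take $f$ as in (1). For a positive contraction $h$, put $q=1_{(\eta,1]}(h)$ and $f'=f-1_{(\eta,1]}(fhf)$. As $\varphi(h)\to0$, we have $h\to0$ strongly, and hence $q\to0$ and $f'\to f$ strongly. Thus $q\precsim f'$ once $\varphi(h)$ is small enough. Indeed, in type II$_1$ we compare traces, and in type III it suffices that $f'\neq0$.

Choose $w$ with $w^*w=q$ and $ww^*\leq f'$, and put $y=wh^{1/2}$. Then $y=f'y$ and $\norm{y^*y-h}\leq\eta$. It follows that
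\[
\norm{hy}\leq\eta^{1/2},\qquad\norm{y^*xy-\varphi(x)h}\leq2\eta,\qquad\norm{y^*x(sy)}\leq\eta.\qedhere
\]
\end{proof}

\section{Factors and subfactors}\label{sec-factors}

In this section, we iterate the correction property to obtain models. Conjugating the generators of an invariant C*-algebra changes the way they sit relative to their translates. The following definition keeps track of this change.

\begin{defn}
Let $(\M,G,\varphi)$ be an ergodic system. A bounded strong-* continuous map $w:U(\M)\to\M$ is \emph{admissible} if for every $\eps>0$ there are a finite set $K\subseteq G$ and $\delta>0$ such that
\[
\norm{w(uv)-v^*w(u)v}<\eps
\]
for all unitaries $u,v$ with $\max_{s\in K}\norm{sv-v}<\delta$.
\end{defn}

The admissible maps form a *-algebra under pointwise operations, and $u\mapsto s(w(u))$ is admissible whenever $w$ is. The map $u\mapsto u^*xu$ is admissible for each $x\in\M$. If a unitary $b\in\M$ implements the action of some $s\in G$, then the constant map $b$ is admissible too, because $\norm{v^*bv-b}=\norm{sv-v}$.

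\begin{prop}\label{prop-iteration}
Let $(\M,G,\varphi)$ be an ergodic system with $G$ amenable, and suppose that $\M$ has the correction property in itself. Let $\D\subseteq\M$ be a separable C*-subalgebra. Let $S$ be a countable, possibly empty, set of unitaries in $\M$, each of which implements an element of $G$. For every $\eps>0$ there is a unitary $u\in\M$ with $\norm{u-1}_\varphi<\eps$ such that the invariant C*-algebra generated by $S$ and $u^*\D u$ is strictly ergodic.
\end{prop}

\begin{proof}
Consider the maps $u\mapsto u^*xu$, for $x$ in a countable dense subset of $\D$, together with the constant maps with values in $S\cup\{1\}$. List all finite products of their translates and adjoints as $w_1,w_2,\dots$, with each product occurring infinitely often. Starting from $u_0=1$, we construct unitaries $u_k$, finite sets $F_k\subseteq G$ and scalars $\lambda_k$ such that
\begin{gather}
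\norm{u_k-u_{k-1}}_\varphi+\norm{u_k^*-u_{k-1}^*}_\varphi<2^{-k}\eps,\label{eq-cauchy}\\
\norm{m_{F_i}(w_i(u_k))-\lambda_i}<2^{-i}\qquad(1\leq i\leq k).\label{eq-constraints}
\end{gather}

Given $u_{k-1}$, put $x=w_k(u_{k-1})$ and $\lambda_k=\varphi(x)$. Let $v$ be a unitary supplied by the correction property for $x$, with a large finite subset of $G$ and a small tolerance, and put $u_k=u_{k-1}v$. Since $\norm{v^*-1}_\varphi=\norm{v-1}_\varphi$, we can make $v$ strong-* close to $1$, which gives \eqref{eq-cauchy}. For $i<k$, the map $m_{F_i}\circ w_i$ is admissible, and conjugation by $v$ preserves the distance to $\lambda_i$. The strict inequalities \eqref{eq-constraints} therefore persist if $v$ is sufficiently invariant. Likewise,
\[
\norm{w_k(u_k)-\lambda_k}_G\leq\norm{w_k(u_k)-v^*xv}+\norm{v^*xv-\lambda_k}_G
\]
can be made less than $2^{-k}$, and \eqref{eq-averages} then provides $F_k$.

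By \eqref{eq-cauchy}, the sequence $(u_k)$ converges strong-* to a unitary $u$ with $\norm{u-1}_\varphi<\eps$. Closed balls are strongly closed, so $\norm{w_i(u)-\lambda_i}_G\leq2^{-i}$ for all $i$. Each product was listed infinitely often, so every $w_i(u)$ is uniform. These elements span a dense subspace of the C*-algebra in the statement, and Lemma \ref{lem-uniform} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-amenable}(1)]
If $G$ is finite, then $m_G(x)=\varphi(x)$ for all $x$, and every model is strictly ergodic. If $G$ is infinite, then outerness excludes type I, so $\M$ is of type II$_1$ or III by Lemma \ref{lem-type}. It has the correction property by Lemma \ref{lem-wandering} and Proposition \ref{prop-correction}. Apply Proposition \ref{prop-iteration} with $S=\emptyset$ and $\D$ weak-* dense.
\end{proof}

For an inclusion, the relevant action is inner, so we construct the element $z$ of Lemma \ref{lem-rotation} directly.

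\begin{proof}[Proof of Theorem \ref{thm-subfactor}]
Let $\varphi$ be the composition of the trace of $\N$ with the conditional expectation. It is invariant under conjugation by $U(\N)$.

Assume (2). Any two $U(\B)$-invariant states agree on $\A$. If $p\in\N'\cap\M$ is a nonzero projection, then the normal state $\varphi(p\,\cdot\,p)/\varphi(p)$ agrees with $\varphi$ on $\A$, and hence on $\M$. Thus $p=1$.

Assume (1). Write $\B=\bigotimes_{l\geq1}M_{n_l}$ with $n_l\geq2$, and let $\B_k$ be the product of the first $k$ tensor factors. The clock and shift matrices of these factors generate a finite group $G_k$ which spans $\B_k$. The locally finite group $G=\bigcup_kG_k$ acts by conjugation, and $(\M,G,\varphi)$ is an ergodic system. By Lemma \ref{lem-type}, the factor $\M$ is of type II$_1$ or III. We claim that it has the correction property.

Fix $k$ and a separable C*-algebra $\B\subseteq\D\subseteq\M$, and take $h$ as in Lemma \ref{lem-cutoff}. Put $\M_k=\B_k'\cap\M$. Then $\M=\B_k\otimes\M_k$ and $\D=\B_k\otimes(\D\cap\M_k)$, and $\varphi$ is the product of the trace of $\B_k$ with $\varphi|_{\M_k}$. Since $h=m_{G_k}(h)$, we have $h\in(\M_k)_\infty$. Lemma \ref{lem-wandering} and \eqref{eq-wandering}, for the trivial group acting on $\M_k$, give $z\in(\M_k)_\infty$ with $hz=0$ and $z^*xz=\varphi(x)h$ for $x\in\D\cap\M_k$. Hence
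\[
z^*xz=P(x)h\qquad(x\in\D),
\]
where $P=\mathrm{id}\otimes\varphi:\M\to\B_k$. The identity $m_{G_k}(P(x)h)=\varphi(x)h$ proves the first condition in \eqref{eq-rotation}.

For the second, let $b_l\in G$ be the clock matrix of the $l$th tensor factor. Then $b_l\to0$ weak-*. Since $P$ is normal and has finite rank,
\[
(b_lxz)^*(b_mxz)=P(x^*b_l^*b_mx)h
\]
tends to zero in norm as $m\to\infty$, for fixed $l$ and $x\in\D$. For every $n$, we can thus find $n$ translates of $xzz^*x^*$ whose sum has norm at most $\norm{x}^2+1$. Every invariant state therefore vanishes on $xzz^*x^*$. As $z$ is fixed by $G_k$ and $k$ is arbitrary, Lemma \ref{lem-rotation} proves the claim.

Proposition \ref{prop-iteration} with $S=G$ now gives a strictly ergodic model $\A$ containing $\B$. The relative Dixmier property follows from \eqref{eq-averages}. A nonzero ideal of an intermediate C*-algebra is $G$-invariant, so it contains an invertible element, as in the proof of Lemma \ref{lem-uniform}.
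\end{proof}

Every II$_1$ factor with separable predual has an irreducible hyperfinite subfactor \cite{popa81}, which gives the following consequence.

\begin{cor}
Every II$_1$ factor with separable predual has a separable weak-* dense C*-subalgebra in which the CAR algebra sits C*-irreducibly and with the relative Dixmier property.
\end{cor}

\section{Actions which are free on the centre}\label{sec-centre}

In this section, we prove Theorem \ref{thm-amenable}(2) and deduce Theorem \ref{thm-z}. Conjugation has no effect on central elements, so we combine it with the classical device of overwriting columns. Finite groups are dealt with as before. Until the proof of Theorem \ref{thm-z}, we therefore fix an ergodic system $(\M,G,\varphi)$ in which $G$ is infinite and amenable and acts essentially freely on the centre.

\subsection{Castles}

Every free ergodic probability measure preserving action of $G$ has a uniquely ergodic compact metric model. For $G=\Zb$ this is \cite{jewett70,krieger72}, and in general it is \cite[Theorem 2]{weiss25}, which rests on \cite{fh18}. Fix such a model for the centre of $\M$, and let $\Q$ consist of the indicator functions of its Borel sets with null boundary. This is an invariant Boolean algebra which is $\norm{\cdot}_\varphi$-dense in the central projections. Each of its members lies between two continuous functions with arbitrarily close integrals. Hence every invariant state of $\M$ agrees with $\varphi$ on $\Q$.
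\medskip

A \emph{castle} $\T$ is a finite family of \emph{towers} $(p_i,T_i)$, with nonzero \emph{bases} $p_i\in\Q$ and nonempty finite \emph{shapes} $T_i\subseteq G$, whose \emph{levels} $tp_i$ ($t\in T_i$) are pairwise orthogonal with sum $1$. We let $\partial_s\T$ denote the sum of the levels $tp_i$ with $st\notin T_i$. A castle is \emph{sufficiently invariant} if $\varphi(\partial_s\T)$ is sufficiently small for all $s$ in a sufficiently large finite set.
\medskip

A castle $\T'$ is \emph{built over} $\T$ if, for each tower $(p,T)$ of $\T'$, the shape $T$ is a disjoint union of \emph{pieces} $T_ic$ with $cp\leq p_i$. This relation is transitive. For fixed $i$, the projections $cp$ arising from all the pieces $T_ic$ form a partition of $p_i$.

\begin{lemma}\label{lem-castles}
Arbitrarily invariant castles can be built over any castle $\T$.
\end{lemma}

\begin{proof}
The Ornstein--Weiss Rokhlin lemma \cite{ow87} (see also \cite{cjkmst18}) gives finitely many towers of central projections, with arbitrarily invariant shapes and pairwise orthogonal levels, which cover all but an arbitrarily small measure. Approximate the bases in $\Q$, remove the overlaps, and add the remainder as a tower of shape $\{e\}$. This yields an arbitrarily invariant castle $\T''$. After subdividing its bases, we may assume that each of its levels lies under, or is orthogonal to, each base $p_i$ of $\T$.

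For a tower $(p,T'')$ of $\T''$, let $T$ be the union of the sets $T_ic$ over all pairs $(i,c)$ with $c\in T''$ and $cp\leq p_i$. The corresponding projections $tcp$, taken over all towers, partition each level $tp_i$. Hence the unions are disjoint, and the pairs $(p,T)$ with $T\neq\emptyset$ form a castle $\T'$ built over $\T$.

Let $tcp$ be a level of $\T'$ and let $s\in G$. The projection $stcp$ meets some level $t'p_{i'}$ of $\T$. If $c'=t'^{-1}stc$ belongs to $T''$, then $c'p\leq p_{i'}$, and so $stc=t'c'\in T$. Therefore
\[
\varphi(\partial_s\T')\leq\sum_{t,t'\in\bigcup_iT_i}\varphi(\partial_{t'^{-1}st}\T''),
\]
and the right side can be made arbitrarily small.
\end{proof}

Let $\M_\T$ be the von Neumann subalgebra of elements $\sum_i\sum_{t\in T_i}ty_i$ with \emph{components} $y_i\in\M p_i$. For $x\in\M$, put
\[
\sigma_i(x)=\sum_{t\in T_i}(t^{-1}x)p_i,\qquad\norm{x}_\T=\sum_i\varphi(p_i)\norm{\sigma_i(x)},
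\]
and let $E_\T(x)\in\M_\T$ have components $\sigma_i(x)/\abs{T_i}$. The seminorm $\norm{\cdot}_\T$ is strongly lower semicontinuous, and $E_\T$ is a conditional expectation. Every invariant state $\psi$ satisfies $\psi(x)=\sum_i\psi(\sigma_i(x))$ and $\psi(p_i)=\varphi(p_i)$. Consequently,
\begin{equation}\label{eq-castle-states}
\psi\circ E_\T=\psi,\qquad\abs{\psi(x)}\leq\norm{x}_\T\leq\norm{x}.
\end{equation}

\begin{lemma}\label{lem-mean}
Let $x\in\M$ and $\eps>0$. Every sufficiently invariant castle $\T$ satisfies
\[
\norm{x}_\T<\norm{x}_G+\eps,\qquad\norm{E_\T(x)-\varphi(x)}_\varphi<\eps,\qquad\sum_i\varphi(p_i)<\eps.
\]
\end{lemma}

\begin{proof}
Cancelling terms gives $\norm{sy-y}_\T\leq2\varphi(\partial_s\T)\norm{y}$, which implies the first inequality. Since $\norm{E_\T(y)}_\varphi^2\leq\norm{y}\norm{y}_\T$, it also implies the second when $x$ is a coboundary. The general case follows from Section \ref{sec-ergodic}, because $E_\T$ is $\norm{\cdot}_\varphi$-contractive. Finally, let $K\subseteq G$ be finite. A tower with $\abs{T_i}<\abs{K}$ lies under $\bigvee_{s\in K}\partial_s\T$, so $\sum_i\varphi(p_i)\leq\abs{K}^{-1}+\sum_{s\in K}\varphi(\partial_s\T)$.
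\end{proof}

\subsection{Adapted endomorphisms}

A *-endomorphism $\theta$ of $\M$ is \emph{adapted} to $\T$ if there are unital *-endomorphisms $\theta_i$ of $\M p_i$ with $\theta(ty)=t\theta_i(y)$ for all $t\in T_i$ and $y\in\M p_i$. Conjugation by a unitary in $\M_\T$ is an example. The following properties are read off from the definition.
\begin{itemize}
\item Endomorphisms adapted to $\T$ are closed under composition, commute with $E_\T$, and are contractive for $\norm{\cdot}_\T$.
\item If $\theta$ is adapted to $\T$, then $\theta(sx)-s\theta(x)$ is supported under $\partial_{s^{-1}}\T$.
\item An endomorphism adapted to a castle built over $\T$ is adapted to $\T$.
\end{itemize}
These endomorphisms will play the role of the almost invariant unitaries. To construct them, we need to make small projections almost orthogonal.

\begin{lemma}\label{lem-separation}
For every $n\in\Nb$, the following holds for all sufficiently small $\delta>0$. If $p$ is a central projection and $q_1,\dots,q_n\in\M p$ are projections with $E(q_l)\leq\delta$, then there are unitaries $u_l\in\M p$ with
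\[
E(\abs{u_l-p}^2)\leq10\delta p,\qquad\Big\|\sum_{l=1}^nu_lq_lu_l^*\Big\|\leq2.
\]
\end{lemma}

\begin{proof}
We work in $\M p$. Let $r$ be the spectral projection of $\sum_lq_l$ for $[0,\delta^{1/2}]$. Then $E(p-r)\leq n\delta^{1/2}$, so we may assume that $E(r)\geq p/2$ and $n\delta\leq1/2$. We claim that there are pairwise orthogonal projections $f_l\leq r$ with $f_l\sim q_l$ and $E(f_l)\leq\delta$.

If $\varphi$ is a trace, then $E$ is the centre-valued trace, and the claim follows by comparison. Otherwise $\M$ is of type III by Lemma \ref{lem-type}. As $r$ has central support $p$, it is then an infinite sum of projections $r_m\sim p$. Since $\sum_mE(r_m)\leq p$, we can partition $p$ into central projections on each of which some $E(r_m)$ is at most $\delta$. Patching gives $r'\leq r$ with $r'\sim p$ and $E(r')\leq\delta$. Dividing $r'$ into $n$ projections equivalent to $p$ proves the claim.

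Choose $y_l$ with $y_l^*y_l=q_l$ and $y_ly_l^*=f_l$, and put $u_l=\exp(\frac\pi2(y_l-y_l^*))$. Then $\abs{u_l-p}^2\leq\frac{\pi^2}2(q_l+f_l)$, which gives the first estimate. A partial isometry $y$ with $y^2=0$ satisfies $\exp(\frac\pi2(y-y^*))y^*y=y$. Here $\norm{y_l^2}=\norm{q_lf_l}\leq\delta^{1/4}$, so the exponential series shows that $\norm{u_lq_l-y_l}$ tends to zero with $\delta$, uniformly in all the data. For small $\delta$ we thus have $\norm{u_lq_lu_l^*-f_l}\leq1/n$, which gives the second estimate.
\end{proof}

\begin{prop}\label{prop-adapted}
Let $\T$ be a castle, let $X\subseteq\M$ be finite, and let $\eps>0$. There is an endomorphism $\theta$ adapted to $\T$ such that $\norm{\theta(x)-x}_\varphi<\eps$ and $\norm{\theta(x)-\varphi(x)}_G<\eps$ for all $x\in X$.
\end{prop}

\begin{proof}
By linearity, we may assume that each $x\in X$ is self-adjoint with $\varphi(x)=0$, and that $\sum_{x\in X}\norm{x}^2\leq1$. Fix a large $n$, and then $\delta<1/n$ small enough for Lemma \ref{lem-separation}. By Lemmas \ref{lem-castles} and \ref{lem-mean}, there is a castle $\T_1=\{(p_i,T_i)\}$ built over $\T$ for which $a=\sum_{x\in X}E_{\T_1}(x)^2$ satisfies $\varphi(a)<\delta^3$. The projections
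\[
q=1_{(\delta,1]}(a),\qquad d=1_{(\delta,1]}(E(q))
\]
belong to $\M_{\T_1}$, with components $q_i$ and $d_i$. We have $a\leq\delta+q$, $\varphi(q)<\delta^2$ and $\varphi(d)<\delta$.
\medskip

We first overwrite the columns under $d$. Call the $i$th tower \emph{bad} if $d_i=p_i$. The sum $b$ of the levels of the bad towers belongs to $\Q$, and $b\leq d$. For a bad tower, put $\theta_i=\mathrm{id}$ and $q_i'=0$. For any other tower, ergodicity allows us to write $d_i=\sum_{s\in G}sr_s$ with central projections $r_s\leq p_i-d_i$. We then put
\[
\theta_i(y)=y(p_i-d_i)+\sum_{s\in G}s(yr_s),\qquad q_i'=\theta_i(q_i).
\]
In both cases $E(q_i')\leq\delta$. Let $\theta'$ be the resulting adapted endomorphism, and let $q'\in\M_{\T_1}$ have components $q_i'$. Then $\theta'(q)\leq q'+b$, and $\theta'(x)-x$ is supported under $d$ for every $x$.
\medskip

We next spread out $q'$. Put $L=\sum_i\abs{T_i}$, and build a castle $\T_2$ over $\T_1$ whose bases have total measure less than $1/(n^2L)$. Fix a tower $(p,T)$ of $\T_2$. For each $i$, group its pieces $T_ic$ into batches of $n$, with fewer than $n$ left over. In each batch, apply Lemma \ref{lem-separation} to the projections $(c^{-1}q_i')p$, obtaining unitaries $u_{i,c}\in\M p$. For the leftover pieces, put $u_{i,c}=p$. Summing over all towers and pieces defines a unitary
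\[
v=\sum_{(p,T)}\ \sum_{(i,c)}\ \sum_{t\in T_i}tc(u_{i,c})\in\M_{\T_1}
\]
with $\norm{v-1}_\varphi^2\leq10\delta$. On the tower $(p,T)$, we have
\[
\Big\|\sum_{t\in T}t^{-1}(vq'v^*)\,p\Big\|=\Big\|\sum_{(i,c)}\abs{T_i}\,u_{i,c}(c^{-1}q_i')u_{i,c}^*\Big\|\leq\frac{2\abs{T}}n+nL.
\]
Hence $\norm{vq'v^*}_{\T_2}\leq3/n$.
\medskip

The endomorphism $\theta=\Ad v\circ\theta'$ is adapted to $\T_1$, and so to $\T$. For $x\in X$ and an invariant state $\psi$, \eqref{eq-castle-states} and the Cauchy--Schwarz inequality give
\[
\abs{\psi(\theta(x))}^2=\abs{\psi(\theta(E_{\T_1}(x)))}^2\leq\psi(\theta(a))\leq\delta+\varphi(b)+\psi(vq'v^*)\leq5/n.
\]
Thus $\norm{\theta(x)}_G<\eps$ if $n$ is large. Also, $\norm{\theta(x)-x}_\varphi\leq2\delta^{1/2}+\norm{vxv^*-x}_\varphi$. This is less than $\eps$ if $\delta$ is small, since $v$ is then strong-* close to $1$.
\end{proof}

\subsection{Construction of the model}

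As in Section \ref{sec-factors}, we correct one product of generators at a time.

\begin{proof}[Proof of Theorem \ref{thm-amenable}(2)]
A \emph{word} is a function $w(a)=(s_1a_{n_1})\cdots(s_ra_{n_r})$ of a sequence $a$ of self-adjoint contractions in $\M$. Put $\partial_w\T=\bigvee_l\partial_{s_l^{-1}}\T$. If $\theta$ is adapted to $\T$, then $w(\theta(a))-\theta(w(a))$ has norm at most $2$ and is supported under $\partial_w\T$, which is a sum of levels. Hence
\begin{equation}\label{eq-word}
\norm{w(\theta(a))-\theta(w(a))}_\T\leq2\varphi(\partial_w\T).
\end{equation}
List the words as $w_1,w_2,\dots$, each infinitely often, so that $w_k$ involves only the first $k$ variables. Choose a sequence $(x_k)$ of self-adjoint contractions, every tail of which is strongly dense in the self-adjoint contractions of $\M$.

Start with the empty tuple $a^{(0)}$ and the castle $\T_0=\{(1,\{e\})\}$. At stage $k$, put $a=(a^{(k-1)},x_k)$, $\lambda_k=\varphi(w_k(a))$ and $\eta=2^{-k}/10$. Build a castle $\T$ over $\T_{k-1}$ with $\varphi(\partial_{w_k}\T)<\eta$. Apply Proposition \ref{prop-adapted} to $\T$, the element $w_k(a)$ and the entries of $a$, with tolerance $\eta$. Call the resulting endomorphism $\theta_k$, and put $a^{(k)}=\theta_k(a)$. By \eqref{eq-word}, \eqref{eq-castle-states} and \eqref{eq-duality}, we have $\norm{w_k(a^{(k)})-\lambda_k}_G<5\eta$. We can therefore build $\T_k$ over $\T_{k-1}$ so that
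\[
\norm{w_k(a^{(k)})-\lambda_k}_{\T_k}+2\varphi(\partial_{w_k}\T_k)<2^{-k}.
\]

For $l>k$, the first $k$ entries of $a^{(l)}$ are obtained from $a^{(k)}$ by applying $\theta_l\circ\dots\circ\theta_{k+1}$, which is adapted to $\T_k$. Thus \eqref{eq-word} gives $\norm{w_k(a^{(l)})-\lambda_k}_{\T_k}<2^{-k}$. Each entry converges strongly as $l\to\infty$, and the limit sequence $a^{(\infty)}$ satisfies
\[
\norm{a_k^{(\infty)}-x_k}_\varphi\leq2^{-k},\qquad\norm{w_k(a^{(\infty)})-\lambda_k}_{\T_k}\leq2^{-k}.
\]
By the first estimate, the invariant C*-algebra generated by $a^{(\infty)}$ is a model. By the second, together with \eqref{eq-castle-states} and \eqref{eq-duality}, every word in $a^{(\infty)}$ is uniform. Lemma \ref{lem-uniform} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-z}]
Let $\alpha$ generate the action. If the centre of $\M$ is diffuse, then the ergodic action on it is essentially free, and Theorem \ref{thm-amenable}(2) applies. Otherwise $\alpha$ cyclically permutes finitely many minimal central projections $p,\alpha(p),\dots,\alpha^{d-1}(p)$ with sum $1$, and $\alpha^d$ is ergodic on the factor $\M p$. This system has a strictly ergodic model $\A_0$. Indeed, we take $\A_0=\M p$ in finite dimensions, and otherwise use Lemma \ref{lem-type} and Theorem \ref{thm-amenable}(1).

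Put $\A=\bigoplus_{l<d}\alpha^l(\A_0)$. An invariant state of $\A$ gives $p$ the mass $1/d$ and is $\alpha^d$-invariant on $\A_0$, so it equals $\varphi$. By Lemma \ref{lem-uniform}, the model $\A$ is strictly ergodic.
\end{proof}

\section{Models on a prescribed C*-algebra}\label{sec-prescribed}

In this section, we prove Theorem \ref{thm-prescribed}. Let $\A$ be a separable, simple, infinite-dimensional C*-algebra with a unique tracial state $\tau$. We assume \emph{strict comparison}: if $a,b\in\A_+$ and $d_\tau(a)<d_\tau(b)$, where $d_\tau(a)=\lim_n\tau(a^{1/n})$, then $a$ is Cuntz subequivalent to $b$. We view $\A$ inside the II$_1$ factor $\M=\pi_\tau(\A)''$.
\medskip

Fix $\beta\in\Aut(\A)$ and extend it to $\M$. For unitaries $u,V\in\M$ and a nonempty finite set $F\subseteq\Zb$, write
\[
\beta_u=\Ad u\circ\beta,\qquad V\cdot u=Vu\beta(V)^*=V\beta_u(V)^*u,\qquad m_F^u=\frac1{\abs{F}}\sum_{s\in F}\beta_u^s.
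\]
The second formula defines an isometric action of $U(\M)$ on itself, and $\beta_{V\cdot u}=\Ad V\circ\beta_u\circ\Ad V^*$.

\begin{theorem}\label{thm-inner}
Let $u\in U(\M)$ be such that $\beta_u$ is ergodic. There is $V\in U(\M)$ such that $w=V\cdot u$ belongs to $\A$ and $\beta_w$ is strictly ergodic on $\A$. In particular, $V^*\A V$ is a strictly ergodic model for $\beta_u$.
\end{theorem}

The proof rests on two lemmas. The first turns approximation in $\norm{\cdot}_\tau$ into approximation in norm. Its proof uses a cyclic shift of the kind familiar from stable uniqueness theorems (cf.\ \cite{de02}).

\begin{lemma}\label{lem-cocycle}
Let $\alpha$ be an automorphism of $\M$ whose nonzero powers are outer. Let $(u_j)$ be unitaries with $\norm{u_j-1}_\tau\to0$, and let $\eps>0$. For all large $j$ there is a unitary $V_j$ with $\norm{V_j-1}_\tau<\eps$ and $\norm{V_j\alpha(V_j)^*-u_j}<\eps$.
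\end{lemma}

\begin{proof}
In $\M_\infty$ we can write $u=\exp(ia)$, where the $a_j$ are self-adjoint with $\norm{a_j}\leq\pi$ and have support projections $q_j$ with $\tau(q_j)\to0$. Choose $N_j\to\infty$ with $N_j\tau(q_j)\to0$. Put $p_{j,m}=\bigvee_{\abs{l}\leq m}\alpha^l(q_j)$ and
\[
g_j=\frac1{N_j}\sum_{m=1}^{N_j}p_{j,m},\qquad h_j=\frac1{N_j}\sum_{m=N_j+1}^{2N_j}p_{j,m}.
\]
Since $p_{j,m-1}\leq\alpha(p_{j,m})\leq p_{j,m+1}$, these sequences define invariant null positive contractions $g$ and $h$. They satisfy $ga=a$ and $hg=g$. Thus $h$ acts as a unit on the possibly nonunital C*-algebra $\J$ generated by $g$ and the elements $\alpha^l(a)$. By Lemma \ref{lem-wandering} and \eqref{eq-wandering}, there is $y\in\M_\infty$ with $hy=0$, $y^*y=h$ and $y^*\alpha^l(y)=0$ for $l\neq0$.

Fix $n,L\in\Nb$ and put $d_k=\exp(ika/n)$ for $0\leq k\leq n$. Define unitaries in $1+\J$ by $c_{k,0}=1$ and $c_{k,l+1}=\alpha(c_{k,l})d_k^*$, and put
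\[
z_0=h^{1/2},\qquad z_k=L^{-1/2}\sum_{l=0}^{L-1}\alpha^{kL+l}(y)\,c_{k,l}\qquad(1\leq k\leq n).
\]
Then $z_k^*z_{k'}=\delta_{k,k'}h$, and telescoping gives $\norm{\alpha(z_k)-z_kd_k}\leq2L^{-1/2}$. Hence the row $Z=(z_0,\dots,z_n)$ and the matrix $D=\diag(d_0,\dots,d_n)$ satisfy $\norm{\alpha(Z)-ZD}\leq2(n/L)^{1/2}$. The map $Y\mapsto ZYZ^*$ is a *-homomorphism on $M_{n+1}(\J)$. Therefore
\[
\Lambda(Y)=1+Z(Y-1)Z^*
\]
defines a distance-nonincreasing homomorphism from the unitaries in $1+M_{n+1}(\J)$ to $U(\M_\infty)$. It sends $D_0=\diag(u,1,\dots,1)$ to $u$.

Let $P$ be the cyclic permutation matrix with $P^*DP=\diag(d_n,d_0,\dots,d_{n-1})$, so that $DPD^*=P\diag(u,d_1^*,\dots,d_1^*)$. Choose a continuous path $\gamma:[0,1]\to U(M_{n+1})$ from $1$ to $P$. Every character of the commutative algebra $C^*(1,a,g)$ sends $a$ to $0$ or $g$ to $1$. Evaluating in both cases shows that
\[
\norm{D\gamma(g)D^*-\gamma(g)D_0}\leq\pi/n.
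\]
Put $W=\Lambda(\gamma(g))$. As $g$ is invariant, $\alpha(W)$ is within $8(n/L)^{1/2}$ of $\Lambda(D\gamma(g)D^*)$. Thus
\[
\norm{W^*\alpha(W)-u}\leq\pi/n+8(n/L)^{1/2},
\]
which is less than $\eps$ for suitable $n$ and $L$. The sequences tending to zero in $\norm{\cdot}_\tau$ form an ideal containing $\J$, so $\norm{W_j-1}_\tau\to0$. Take $V_j=W_j^*$.
\end{proof}

The second lemma is a correction property inside $\A$. Its essential feature is that the set $F$ does not depend on $j$.

\begin{lemma}\label{lem-uniform-correction}
Suppose that $\beta_u$ is ergodic and that $w_j\in U(\A)$ satisfy $\norm{w_j-u}_\tau\to0$. Let $X\subseteq\A$ be finite and let $\eps>0$. There is a finite set $F\subseteq\Zb$ such that, for infinitely many $j$, some $v\in U(\A)$ satisfies
\[
\norm{v-1}_\tau<\eps,\qquad\norm{v\cdot w_j-w_j}<\eps,\qquad\norm{m_F^{v\cdot w_j}(x)-\tau(x)}<\eps\quad(x\in X).
\]
\end{lemma}

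\begin{proof}
Let $\A_\omega$ be the norm ultrapower of $\A$ along a free ultrafilter $\omega$. Equip it with the automorphism $\gamma=(\beta_{w_j})_j$ and the invariant state $\varphi=\lim_\omega\tau$. Let $\E\subseteq\A_\omega$ be the invariant C*-subalgebra of elements $x$ for which $\rho(x)=\lim_\omega x_j$ exists in $(\M,\norm{\cdot}_\tau)$. It contains $\A$. The *-homomorphism $\rho:\E\to\M$ is surjective by Kaplansky's theorem, and it satisfies $\rho\circ\gamma=\beta_u\circ\rho$ and $\varphi|_\E=\tau\circ\rho$. Ergodicity of $\beta_u$ therefore gives \eqref{eq-standing}.

We show that $\E$ has the wandering property in $\A_\omega$. Let $X'\subseteq\E$ be a finite set of contractions, let $K\subseteq\Zb\setminus\{0\}$ be finite, and let $0<\eta<1/2$. By Lemma \ref{lem-type}, we may choose a projection $f\in\M$ as in Lemma \ref{lem-wandering}(1) for $\beta_u$, $\rho(X')$, $K$ and $\eta$. Lift it to a positive contraction $g\in\E$. List the elements $g(x-\varphi(x))g$ and $gx\gamma^s(g)$, for $x\in X'$ and $s\in K$, as $r_1,\dots,r_m$. Then $\norm{\rho(r_l)}<\eta$, and $m$ does not depend on $\eta$. Put $\kappa=(m+1)\eta^2$.

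Let $h\in\E$ be a positive contraction with $\varphi(h)<\eta^2\tau(f)$, and define
\[
c=(1-g)+h+\sum_{l=1}^mr_lr_l^*,\qquad b=\Big(1-\frac c{2\kappa}\Big)_+.
\]
Then $\tau(f\rho(c))\leq\kappa\tau(f)$, and so $\varphi(b)\geq\tau(f\rho(b))\geq\tau(f)/2$. Represent $h$ by positive contractions $h_j$ and $c$ by positive elements $c_j$, and put $b_j=(1-c_j/(2\kappa))_+$. For $\omega$-almost all $j$,
\[
d_\tau((h_j-\eta)_+)\leq\tau(h_j)/\eta<\tau(b_j)\leq d_\tau(b_j).
\]
By strict comparison and \cite[Proposition 2.4]{rordam92}, there are $y_j\in\A$ with $y_j^*y_j=(h_j-2\eta)_+$ and $y_jy_j^*\in\overline{b_j\A b_j}$. The resulting contraction $y\in\A_\omega$ satisfies $\norm{y^*cy}\leq2\kappa$. Hence $(1-g)y$, $hy$ and each $r_l^*y$ have norm at most $(2\kappa)^{1/2}$. It follows that
\[
\norm{y^*xy-\varphi(x)h}\leq5(2\kappa)^{1/2}+2\eta,\qquad\norm{y^*x\gamma^s(y)}\leq3(2\kappa)^{1/2}
\]
for $x\in X'$ and $s\in K$. These bounds tend to zero with $\eta$, which proves the wandering property.

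Proposition \ref{prop-correction} now gives a unitary $v=(v_j)\in\A_\omega$ with $\norm{v-1}_\varphi<\eps$, $\norm{\gamma(v)-v}<\eps$ and $\norm{v^*xv-\tau(x)}_\Zb<\eps$ for $x\in X$. For a sufficiently long interval $F$, we thus have $\norm{m_F(v^*xv)-\tau(x)}<\eps$ for all $x\in X$. These inequalities hold in $\omega$-almost every coordinate. It remains to note that $\norm{v_j\cdot w_j-w_j}=\norm{\beta_{w_j}(v_j)-v_j}$ and $m_F^{v_j\cdot w_j}(x)=v_j\,m_F^{w_j}(v_j^*xv_j)\,v_j^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inner}]
We first describe one step of the construction. Suppose that $\beta_u$ is ergodic and that $w\in U(\A)$ satisfies $\norm{u-w}<r$. Let $X\subseteq\A$ be a finite set of contractions, and let $\eps>0$ satisfy $\norm{u-w}+2\eps<r$. We claim that there are $V\in U(\M)$, $w'\in U(\A)$, $0<r'<\eps$ and a finite set $F\subseteq\Zb$ such that:
\begin{enumerate}
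\item $\norm{V-1}_\tau<2\eps$ and $\norm{V\cdot u-w'}<r'$;
\item $\norm{w'-w}+r'<r$;
\item $\norm{m_F^{w''}(x)-\tau(x)}<2\eps$ for all $x\in X$ and all unitaries $w''$ with $\norm{w''-w'}\leq r'$.
\end{enumerate}

Write $uw^*=\exp(ia)$ with $a=a^*$ and $\norm{a}\leq\pi$. Applying Kaplansky's theorem to $a$ gives $w_j\in U(\A)$ with $\norm{w_j-u}_\tau\to0$ and $\norm{w_j-w}\leq\norm{u-w}$. Take $F$ from Lemma \ref{lem-uniform-correction}, and choose $0<r'<\eps$ with $2r'\max_{s\in F}\abs{s}<\eps$. By Lemma \ref{lem-type}, Lemma \ref{lem-cocycle} applies to $\beta_u$ and the unitaries $w_ju^*$. For all large $j$, it gives a unitary $V'$ with $\norm{V'-1}_\tau<r'$ and $\norm{V'\cdot u-w_j}<r'$. Fix such a $j$ for which Lemma \ref{lem-uniform-correction} also provides a unitary $v$, and put $V=vV'$ and $w'=v\cdot w_j$. Then (1) and (2) hold, and (3) follows from $\norm{\beta_{w''}^s-\beta_{w'}^s}\leq2\abs{s}\norm{w''-w'}$.

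Now iterate, starting with $w=1$ and $r=3$ and replacing $(u,w,r)$ by $(V\cdot u,w',r')$ at each step. Use summable tolerances, and finite sets increasing to a dense subset of the unit ball of $\A$. By (2), the successive closed balls are nested, so they shrink to a unitary $w\in\A$. By (3) and Lemma \ref{lem-uniform}, $\beta_w$ is strictly ergodic on $\A$. By (1), the products $V_k\cdots V_1$ of the successive unitaries converge in $\norm{\cdot}_\tau$ to a unitary $V$, and $V\cdot u=w$ for the original $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-prescribed}]
The algebra $\A$ has strict comparison by \cite{rordam04}, and $\pi_\tau(\A)''\cong\R$ by \cite{connes76}. Since $\A\cong\A\otimes\bigotimes_\Zb\Z$ by \cite{js99}, we may let $\beta$ be the identity on the first tensor factor and the shift on the second. Every nonzero power of the shift is outer on $\bigotimes_\Zb\R$, so every nonzero power of $\beta$ is outer on $\pi_\tau(\A)''$. By Lemma \ref{lem-type}, the same holds for any ergodic automorphism $\alpha$ of $\R$. Any two automorphisms of $\R$ with this property are outer conjugate \cite{connes75}. Thus $\alpha$ is conjugate to some $\beta_u$, and Theorem \ref{thm-inner} applies.
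\end{proof}

Theorem \ref{thm-inner} also determines which outer classes contain a strictly ergodic automorphism.

\begin{cor}
Let $\A$ be separable, simple and infinite-dimensional, with a unique tracial state $\tau$ and strict comparison. For $\beta\in\Aut(\A)$, the following are equivalent:
\begin{enumerate}
\item $\Ad w\circ\beta$ is strictly ergodic for some $w\in U(\A)$.
\item Every nonzero power of $\beta$ is outer on $\pi_\tau(\A)''$.
\end{enumerate}
\end{cor}

\begin{proof}
If (1) holds, then $\beta_w$ is ergodic on $\M$, because a nontrivial fixed projection would give a second invariant state on $\A$. Lemma \ref{lem-type} then gives (2). Conversely, Marrakchi and Vaes \cite[Theorem 3.2]{mv24} showed that an automorphism of a II$_1$ factor with separable predual whose nonzero powers are outer has an ergodic inner perturbation. Thus (2) implies (1) by Theorem \ref{thm-inner}.
\end{proof}

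\section{Examples}\label{sec-examples}

In this section, we consider two actions on $\R$ by permutations of tensor factors. The first is the example from the introduction.

\begin{example}
The shift on $\R=\bigotimes_\Zb M_n$ is ergodic and has Connes--St\o rmer entropy $\log n$ \cite{cs75}. Its usual UHF model has invariant pure states, whose left kernels are nontrivial invariant left ideals. By Theorem \ref{thm-prescribed}, the same automorphism is strictly ergodic on another weak-* dense copy of that UHF algebra, and also on a weak-* dense copy of $\Z$. In particular, $\Z$ has strictly ergodic automorphisms whose tracial extensions have entropy $\log n$, for every $n\geq2$.
\end{example}

The second shows that Theorem \ref{thm-amenable}(1) fails without outerness, even if we ask only for strong minimality.

\begin{example}\label{ex-inner}
Let the group $G$ of finitely supported permutations of $\Nb$ act on $\R=\bigotimes_\Nb M_2$. The action is ergodic, since any finite set of tensor factors can be moved off itself. Each $s\in G$ is implemented by the permutation unitary $u_s$ in the CAR algebra. Fix a pure state $\rho$ of $M_2$, and extend $\bigotimes_\Nb\rho$ from the CAR algebra to a state $\psi$ on $\R$. Then $\psi(u_s)=1$, so every $u_s$ fixes the GNS vector $\xi$, and $\psi$ is invariant.

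Consider the normal map $T(x)=\sum_{s\in S_3}\operatorname{sgn}(s)\,sx$. It is nonzero, because $\bigwedge^3M_2\neq0$. On the other hand, $\sum_{s\in S_3}\operatorname{sgn}(s)u_s=0$, because $\bigwedge^3\C^2=0$. Hence
\[
T(x)\xi=\sum_{s\in S_3}\operatorname{sgn}(s)\,u_sx\xi=0\qquad(x\in\R).
\]
If $\A\subseteq\R$ is any weak-* dense invariant C*-subalgebra, then $T(\A)$ is a nonzero subspace of $\A$. The proper invariant closed left ideal $\{x\in\A:\psi(x^*x)=0\}$ contains it. Thus $(\A,G)$ is not strongly minimal.
\end{example}

\end{document}
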